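\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\el}{\mathrm{el}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\weakto}{\rightharpoonup}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Tr}{\operatorname{Tr}}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lmm}[thrm]{Lemma}
\newtheorem{prpstn}[thrm]{Proposition}
\newtheorem{rmrk}[thrm]{Remark}

\begin{document}
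\title{Sharp energy asymptotics and optimal shape of a martensitic nucleus in the cubic-to-tetragonal phase transformation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the geometrically linear three-well model for a martensitic nucleus of volume $V$ and arbitrary shape in an austenitic matrix. Its minimal energy is known to be of order $V^{9/11}$. We show that all nuclei with energy of this order decompose into thin plates along the $\{110\}$ planes, made of layers of twins. For incompressible elasticity we identify the $\Gamma$-limit, and with it the prefactor of the energy and of the nucleation barrier. The optimal nucleus is then a single plate. It is not convex, since its layers enclose austenite. For compressible elasticity we obtain upper and lower bounds of the same form, which differ by about $5\%$ in the standard case of unit moduli.
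\end{abstract}

\section{Introduction}
Martensitic phase transformations are commonly modeled by a nonconvex elastic energy, whose wells represent the phases, together with an interfacial energy that fixes a length scale \cite{BJ,Bha}. Following Kohn and M\"uller \cite{KM92,KM94}, most rigorous results on such models are scaling laws. One proves upper and lower bounds on the minimal energy that agree up to a factor, and reads the construction behind the upper bound as a picture of the microstructure. A scaling law does not show, however, that states of low energy resemble this picture.

The distinction is particularly relevant for nucleation, where the geometry is the main unknown. Conti, Diermeier, Melching and Zwicknagl \cite{CDMZ} found the scaling of the energy of a planar rectangular nucleus, and proposed their result as a step towards the full nucleation problem, in which the shape is free. For the cubic-to-tetragonal transformation in three dimensions, Kn\"upfer, Kohn and Otto \cite{KKO} proved that the minimal energy among all nuclei of volume $V\ge1$ is of order $V^{9/11}$, with a lens-shaped construction for the upper bound. We address here the prefactor in this law and the shape of the nuclei that attain it.

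Let us introduce the model. The austenite has stress-free strain $0$, and the three variants of martensite have stress-free strains $A_i:=\mathrm{Id}-3e_i\otimes e_i$. A configuration is a function $\chi\in BV(\R^3;\{0,1\}^3)$ with $\chi_M:=\chi_1+\chi_2+\chi_3\le1$. We set $A_\chi:=\sum_i\chi_iA_i$, $e(u):=(\nabla u+\nabla u^T)/2$ and
\begin{equation}\label{eq:J}
J:=J^\el+J^s,\qquad J^\el(\chi):=\inf_{\nabla u\in L^2}\int_{\R^3}W(e(u)-A_\chi)\dd x,\qquad J^s(\chi):=\sum_{i=1}^3|D\chi_i|(\R^3).
\end{equation}
Here $W$ is a general elastic energy with cubic symmetry,
\[
W(a):=\alpha|a^v|^2+\beta|a^d|^2+\gamma|a^o|^2,\qquad \alpha\in(0,\infty],\quad\beta,\gamma\in(0,\infty),
\]
where $a^v$, $a^d$ and $a^o$ are the volumetric, the trace-free diagonal and the off-diagonal part of $a$. The model of \cite{KKO} is $\alpha=\beta=\gamma=1$. The value $\alpha=\infty$ stands for the constraint $\operatorname{div}u=0$, so that both the transformation and the elastic deformation preserve volume. We are interested in
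\[
\calI(V):=\inf\Big\{J(\chi):\int_{\R^3}\chi_M\dd x=V\Big\}\qquad\text{as }V\to\infty .
\]

To describe the limit we need coordinates adapted to a plate. For a cyclic permutation $(i,j,k)$ of $(1,2,3)$ let $N_i:=\{(e_j\pm e_k)/\sqrt2\}$, and let $N:=N_1\cup N_2\cup N_3$. If $n\in N_i$, then $n^*$ denotes the other element of $N_i$. A \emph{frame} consists of a normal $n\in N_i$ and of centers $x_V\in\R^3$. Its \emph{plate coordinates} $(y,z)\in\R^2\times\R$ are given by
\[
x=x_V+V^{4/11}(y_1n^*+y_2e_i)+V^{3/11}zn .
\]
Two frames are \emph{separated} if their normals differ, or if the centers of one tend to infinity in the coordinates of the other. The limiting objects, called \emph{profiles}, are the elements of
\[
\calA:=\big\{\varphi\in L^6(\R^3):\ \nabla\varphi\in L^2,\ \partial_z\varphi\in\{-1,0,1\}\text{ a.e.}\big\}.
\]
We say that configurations $\chi^V$ \emph{converge to $\varphi$ in a frame} if, in plate coordinates and weakly-$*$ in $L^\infty$,
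\begin{equation}\label{eq:conv}
\chi^V_i\weakto\tfrac13|\partial_z\varphi|,\qquad\chi^V_j\weakto\tfrac23(\partial_z\varphi)_-,\qquad\chi^V_k\weakto\tfrac23(\partial_z\varphi)_+ .
\end{equation}
Then $\chi^V_M\to|\partial_z\varphi|$ strongly in $L^1_\loc$. Thus $\{\partial_z\varphi=0\}$ is austenite, and $\{\partial_z\varphi=\pm1\}$ are two twinned phases with volume ratio $1:2$. For almost every $y$ one has $\varphi(y,z)\to0$ as $|z|\to\infty$, so that each column contains equal amounts of the three variants.

A \emph{layer} in the column $y$ is a maximal open interval on which $\varphi(y,\cdot)$ is affine with slope $1$ or $-1$. Let $\ell(y,z)$ be the length of the layer containing $z$, and $\ell(y,z):=0$ if there is none. We define
\[
\calV(\varphi):=\int_{\R^3}|\partial_z\varphi|,\qquad\calD(\varphi):=\int_{\R^3}|\nabla_y\varphi|^2,\qquad\calB(\varphi):=\int_{\{\partial_z\varphi\ne0\}}\ell^{-2/3}.
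\]
If $\calB(\varphi)$ is finite, it equals $\int_{\R^2}\sum_I|I|^{1/3}\dd y$, where $I$ runs over the layers in the column $y$.

Two numbers that do not depend on the material enter the result. The first is
\[
c_*:=\inf\{\calD(\varphi)+\calB(\varphi):\varphi\in\calA,\ \calV(\varphi)=1\}.
\]
The second is the energy per unit length in the scalar Kohn--M\"uller model, $\kappa:=\lim_{L\to\infty}k(L)/L$, where
\begin{equation}\label{eq:k}
k(L):=\inf\Big\{\int_R|\partial_s\Phi|^2+\tfrac13|\partial_t^2\Phi|(R):\ \Phi\in H^1(R),\ \partial_t\Phi\in\{2,-1\},\ \Phi(0,\cdot)=0\Big\}
\end{equation}
and $R=(0,1)\times(0,L)$. We shall see that $c_*,\kappa\in(0,\infty)$. Finally, we set
\begin{gather*}
p_+:=4\Big(\frac1{2\gamma}+\frac3{4\alpha+2\beta}\Big)^{-1},\qquad p_-:=4\Big(\frac1{2\gamma}+\frac3{4\alpha}\Big)^{-1},\qquad b_\pm:=\kappa\,(4p_\pm+16\gamma)^{1/3},\\
\calE_\pm(\varphi):=\int_{\R^3}\big(p_\pm|\partial_{y_1}\varphi|^2+2\gamma|\partial_{y_2}\varphi|^2\big)+b_\pm\calB(\varphi),\qquad c_\pm:=(2\gamma p_\pm)^{1/11}b_\pm^{9/11}c_* .
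\end{gather*}
For $\alpha=\infty$ we have $p_+=p_-=8\gamma$, and we write $\calE$ for $\calE_+=\calE_-$. Our main result is the following.

\begin{thrm}\label{th:main}
For all elastic moduli,
\[
0<c_-\le\liminf_{V\to\infty}V^{-9/11}\calI(V)\le\limsup_{V\to\infty}V^{-9/11}\calI(V)\le c_+ .
\]
If $\alpha=\infty$, then the following holds with $\bar c:=c_+=c_-=(2^{16}3^3\gamma^5\kappa^9)^{1/11}c_*$.
\begin{itemize}
\item[(i)] \emph{Energy.} $V^{-9/11}\calI(V)\to\bar c$.
\item[(ii)] \emph{Single plate.} Let $\chi^V$ have volume $V\to\infty$ and satisfy $J(\chi^V)/\calI(V)\to1$. Then $J^\el(\chi^V)/J(\chi^V)\to5/11$. A subsequence converges, in a suitable frame, to a minimizer $\varphi$ of $\calE$ under the constraint $\calV=1$, and $\chi_M^V\to|\partial_z\varphi|$ in $L^1(\R^3)$ in plate coordinates. Every minimizer arises in this way.
\item[(iii)] \emph{Shape.} For every such minimizer there is a set of columns of positive measure in which austenite is enclosed between martensite. In particular, there is $\eps>0$ such that for large $V$ all convex nuclei of volume $V$ have energy at least $(1+\eps)\calI(V)$.
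\item[(iv)] \emph{Barrier.} For a driving force $\theta>0$ let $\Gamma(\theta):=\inf\sup_{t\ge0}\big(J(\chi^t)-\theta\int\chi^t_M\big)$, with the infimum over all $L^1$-continuous paths that start from $\chi=0$ and whose volume tends to infinity. Then
\[
\lim_{\theta\to0}\theta^{9/2}\,\Gamma(\theta)=\tfrac2{11}\big(\tfrac9{11}\big)^{9/2}\bar c^{\,11/2}.
\]
\end{itemize}
\end{thrm}

This is deduced in Section \ref{sec:conclusion} from a description of all configurations with the optimal scaling. For $\alpha=\infty$ the description is a $\Gamma$-convergence statement.

\begin{thrm}\label{th:gamma}
Let the elastic moduli be arbitrary.
\begin{itemize}
\item[(i)] Let $\chi^V$ have volume $V\to\infty$ and satisfy $J(\chi^V)\le CV^{9/11}$. Then there are a subsequence and at most countably many pairwise separated frames, in which $\chi^V$ converges to profiles $\varphi_j$, such that
\[
\sum_j\calV(\varphi_j)=1\qquad\text{and}\qquad\liminf V^{-9/11}J(\chi^V)\ge\sum_j\calE_-(\varphi_j).
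\]
\item[(ii)] For every frame and every $\varphi\in\calA$ with $\calV(\varphi)=1$ and $\calB(\varphi)<\infty$ there are configurations $\chi^V$ of volume $V$ which converge to $\varphi$ and satisfy $\limsup V^{-9/11}J(\chi^V)\le\calE_+(\varphi)$.
\end{itemize}
\end{thrm}
\begin{proof}
Part (ii) is Theorem \ref{th:upper}, and part (i) is Theorem \ref{th:lower}.
\end{proof}

For compressible materials the two bounds do not coincide, and we do not prove that the limit in Theorem \ref{th:main} exists. The gap is small. One has $c_+/c_-<1.011$ for an isotropic material with Poisson ratio $0.3$, and $c_+/c_-<1.051$ for the moduli of \cite{KKO}. In the latter case, at least $94\%$ of an optimal nucleus lies in one plate (Remark \ref{rem:compressible}). We also leave open whether the minimizer of $\calE$ is unique up to symmetries.

\subsection{Comparison to the literature and new contributions}
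The classical theory predicts habit planes and twin fractions from compatibility, and compares the energies of inclusions of prescribed form \cite{Bha,Kha}. Scaling laws without an ansatz on the shape were proven for two wells in \cite{KK,AKKR}, for the cubic-to-tetragonal transformation in \cite{KKO,KO,BG}, and for models without gauge invariance in \cite{RT}. For fixed domains we refer to \cite{CDMZ}, to the recent paper \cite{CM}, and to the references therein. These works determine the energy up to a multiplicative constant.

Finer results are known in simpler situations. Conti \cite{Conti} proved asymptotic self-similarity of minimizers in the scalar Kohn--M\"uller model. Otto and Viehmann \cite{OV} established a sharp constant for domain branching in a ferromagnetic slab, and we follow them in expressing the constant through a reduced anisotropic problem. Kn\"upfer and Stantejsky \cite{KS} studied the limiting shape of a magnetic domain, which has no internal microstructure.

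Stress-free states of the three-well problem are simple laminates, by Dolzmann and M\"uller \cite{DM}, and Capella and Otto \cite{CO09,CO12} made this quantitative. Simon \cite{Simon,SimonH} classified the weak limits in the branching regime, in the absence of austenite, and studied their regularity. To our knowledge, neither the prefactor nor the limiting shape was known for a twinned nucleus of free shape.

From \cite{KKO,CO12} we take the splitting of the strain into six almost one-dimensional waves, and from \cite{KKO} the use of the identity $\det A_\chi=-2\chi_M$. The extraction of profiles follows the concentration-compactness method \cite{Lions}. The main new ingredients are
\begin{itemize}
\item a localized form of the cubic identity, which shows that no volume escapes from the plates (Proposition \ref{prop:vanishing});
\item a blow-up at the scale of the twins, which yields strong compactness and the layered structure (Proposition \ref{prop:structure});
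\item a reduction to the scalar problem \eqref{eq:k} along oblique slices, without loss in the constant (Proposition \ref{prop:plate});
\item a construction for arbitrary profiles which needs no regularity of the optimal branching pattern (Theorem \ref{th:upper}).
\end{itemize}

\subsection{Notation}
The letter $C$ denotes constants that may vary, but do not depend on $V$. We write $a\odot b:=(a\otimes b+b\otimes a)/2$ and $[a]_\rho:=\max\{-\rho,\min\{a,\rho\}\}$. Components orthogonal to $m\in N$ are denoted by $\xi_m^\perp$ and $\nabla_m^\perp$.

\medskip\noindent{\bf Crystallography.}
For $(i,j,k)$ cyclic and $m\in N_i$ we set $D_m:=D_i:=e_j\otimes e_j-e_k\otimes e_k=2m\odot m^*$. Then
\begin{equation}\label{eq:wells}
A_1=D_1+2D_2=-(D_1+2D_3),\qquad A_3=D_1-D_2,\qquad A_2=-(D_1-D_3).
\end{equation}
By cubic symmetry, statements about one frame need only be proven for $n\in N_1$ and centers at the origin.

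\medskip\noindent{\bf Energy.}
We set $\delta:=V^{-1/11}$ and measure lengths in units of $V^{3/11}$, that is, we replace $\chi$ by $\chi(\delta^{-3}\cdot)$. The volume constraint and the energy $V^{-9/11}J$ become
\[
\delta^2\int_{\R^3}\chi_M\dd x=1,\qquad I_\delta(\chi):=J^\el(\chi)+\delta^3J^s(\chi).
\]
In these units a plate has thickness of order $1$ and diameter of order $1/\delta$, and the twins have width of order $\delta$. Writing $x=x'+zn$ with $x'\perp n$, the plate coordinates are $(y,z)=(\delta x',z)$, and $\dd y\dd z=\delta^2\dd x$. Accordingly we use
\[
\|v\|_p:=\Big(\delta^2\int_{\R^3}|v|^p\dd x\Big)^{1/p},\qquad K^n_\delta(Z):=\{x:\delta|x'|<Z,\ |x\cdot n|<Z\}.
\]
In plate coordinates the cylinder $K^n_\delta(Z)$ is a fixed set $K(Z)$.

\medskip\noindent{\bf Fourier representation.}
Let $W^*(\sigma):=\alpha^{-1}|\sigma^v|^2+\beta^{-1}|\sigma^d|^2+\gamma^{-1}|\sigma^o|^2$. For $\xi\ne0$ and symmetric $a$ we define
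\begin{equation}\label{eq:M}
M(\xi,a):=\min_{b\in\R^3}W(a-b\odot\xi)=\max\{2\sigma:a-W^*(\sigma):\ \sigma=\sigma^T,\ \sigma\xi=0\}.
\end{equation}
The form $W^*$ is positive definite on $\{\sigma\xi=0\}$, also if $\alpha=\infty$. Hence $M(\xi,\cdot)$ is a finite quadratic form with kernel $\{b\odot\xi\}$, and it is smooth, even and $0$-homogeneous in $\xi$. We extend it to a Hermitian form and set $\calM(F):=\int M(\xi,\hat F(\xi))\dd\xi$, with the unitary Fourier transform. Then $\calM(F)\le C\int|F|^2$, and by Plancherel's theorem
\begin{equation}\label{eq:fourier}
J^\el(\chi)=\calM(A_\chi)=\calM(A_\chi-e(u))\qquad\text{whenever }\nabla u\in L^2 .
\end{equation}

\begin{lmm}\label{lem:Q}
For $n\in N_i$ and $\eta\in\R^3$ let $Q_n^+(\eta):=M(n,2n^*\odot\eta)$ and $Q_n^-(\eta):=\min_{r\in\R}M(n,2n^*\odot\eta+rA_i)$. Then
\[
Q_n^\pm(\eta)=p_\pm(\eta\cdot n^*)^2+2\gamma(\eta\cdot e_i)^2 .
\]
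In particular, $Q^\pm_m(n)=q_\pm:=\frac14p_\pm+\gamma$ for $m\in N\setminus N_i$, and $b_\pm=\kappa(16q_\pm)^{1/3}$.
\end{lmm}
\begin{proof}
The admissible stresses in \eqref{eq:M} are $\sigma=s_1n^*\otimes n^*+s_2e_i\otimes e_i+2s_3n^*\odot e_i$. They satisfy $\sigma:A_i=s_1-2s_2$ and
\[
2\sigma:(2n^*\odot\eta)=4s_1\eta\cdot n^*+4s_3\eta\cdot e_i,\qquad W^*(\sigma)=\frac{(s_1+s_2)^2}{3\alpha}+\frac{(s_1-2s_2)^2}{6\beta}+\frac{s_1^2+4s_3^2}{2\gamma}.
\]
For $Q^+_n$ we optimize in $s_2$, which turns the first two terms of $W^*$ into $3s_1^2/(4\alpha+2\beta)$. For $Q_n^-$ the minimization in $r$ imposes $s_1=2s_2$, which turns them into $3s_1^2/(4\alpha)$. It remains to maximize in $s_1$ and $s_3$.
\end{proof}

\section{Upper bound}\label{sec:upper}
In Section \ref{sec:constructions} we prove Theorem \ref{th:gamma}(ii). In Section \ref{sec:comments} we discuss the limit problem.

\subsection{Explicit constructions}\label{sec:constructions}
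We begin with the planar pattern that will fill the layers. An almost optimal pattern for \eqref{eq:k} need not have finite perimeter in the $s$ direction. Part (iii) of the next lemma will allow us to repair this at negligible cost.

\begin{lmm}[Planar branching]\label{lem:KM}
\begin{itemize}
\item[(i)] The limit $\kappa$ exists and belongs to $(0,\infty)$.
\item[(ii)] For every $\eps>0$ there are $L>0$ and $\Phi\in H^1((0,1)\times\T)$, $\T:=\R/L\mathbb Z$, such that $\Phi$ is odd in $t$, $\partial_t\Phi\in\{2,-1\}$, $\Phi(0,\cdot)=0$, and $X:=\one_{\{\partial_t\Phi=2\}}$ satisfies
\[
k_1+k_2\le\kappa+\eps,\qquad k_1:=\int_0^1\!\fint_\T|\partial_s\Phi|^2,\qquad k_2:=\frac1L|\partial_tX|((0,1)\times\T).
\]
\item[(iii)] Extend $\Phi$ and $X$ to even $2$-periodic functions of $s$, and let $X_\sigma$ be a mollification of $X$ at scale $\sigma$. Then $\|X_\sigma-X\|_{L^1}+\sigma\|\partial_sX_\sigma\|_{L^1}=o(\sigma^{2/3})$ as $\sigma\to0$.
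\end{itemize}
\end{lmm}
\begin{proof}
(i): The term $\frac13|\partial_t^2\Phi|(R)$ is the integral in $s$ of the number of jumps of $\partial_t\Phi(s,\cdot)$. Restriction to subintervals shows that $k$ is superadditive, so $k(L)/L$ converges to its supremum. If a competitor for $k(1)$ has energy less than $1$, then $\Phi(s,\cdot)$ is affine for some $s$, and $\frac1{12}\le\int_0^1\Phi(s,t)^2\dd t\le\int_R|\partial_s\Phi|^2$. Hence $\kappa\ge\frac1{12}$.

Finiteness follows from the branching construction of \cite{KM94}. Let $S_j$ be $2^{-j}$-periodic and equal to $\min\{2t,2^{-j}-t\}$ on $[0,2^{-j}]$, so that $0\le S_{j+1}\le S_j\le2^{-j}$. For $3^{-j-1}<s<3^{-j}$ set $\Phi:=\min\{S_j(t),S_{j+1}(t)+h_j(s)\}$, where $h_j$ grows affinely from $0$ to $2^{-j}$. This strip costs at most $C(3/4)^j+C(2/3)^j$ per unit length.

(ii): Take a competitor for $k(L')$ with energy at most $k(L')+1$. We form its minimum with $2t$ and with $L'-t$, and then the maximum with $-t$ and with $2(t-L')$. These operations preserve the slopes and the values at $s=0$, and do not increase $|\partial_s\Phi|$. Each adds at most one jump per line, because the difference of the two functions involved is monotone in $t$. The result vanishes at $t=0$ and $t=L'$. Its odd $2L'$-periodic extension has energy at most $(k(L')+5)/L'$ per unit length, and we take $L'$ large.

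(iii): It suffices to show that a translation by $h$ changes $X$ by $o(|h|^{2/3})$ in $L^1$. Translations in $t$ give $O(|h|)$. As $X$ takes only the values $0$ and $1$, this also shows that its Fourier modes of order $|j|>\Lambda$ in $t$ have squared $L^2$ norm at most $C/\Lambda$. Let $\Phi_j(s)$ be the Fourier coefficients of $\Phi$, and recall that $3X=\partial_t\Phi+1$. For $h>0$ and $\Lambda:=\Lambda_0h^{-2/3}$ we obtain
\[
h^{-2/3}\|X(\cdot+h,\cdot)-X\|_{L^2}^2\le C\Lambda_0^2\sum_{|j|\le\Lambda}\frac{j^2}{\Lambda^2}\|\Phi_j'\|_{L^2}^2+\frac C{\Lambda_0}.
\]
The sum tends to zero as $h\to0$ by dominated convergence, and $\Lambda_0$ is arbitrary.
\end{proof}

\begin{lmm}[Density]\label{lem:density}
Let $\varphi\in\calA$ with $\calB(\varphi)<\infty$. There are compactly supported, piecewise affine $\varphi_k\in\calA$ such that $\nabla\varphi_k\to\nabla\varphi$ in $L^2$ and $\limsup\calB(\varphi_k)\le\calB(\varphi)$.
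\end{lmm}
\begin{proof}
We make three successive approximations. We write $b(y):=\sum_I|I|^{1/3}$ and repeatedly use that the cube root is subadditive. In particular, $\sup_z|\varphi(y,z)|^{1/3}\le b(y)$.

\medskip\noindent{\bf Step 1. Truncation in $z$.}
Let $\varphi^Z:=[\varphi]_{(Z-|z|)_+}$. Then $\varphi^Z\in\calA$, and $\nabla\varphi^Z\to\nabla\varphi$ in $L^2$ as $Z\to\infty$. Since $\varphi(y,\cdot)$ is $1$-Lipschitz, the set $\{z:|\varphi(y,z)|<Z-|z|\}$ is an interval. Outside it, $\varphi^Z(y,\cdot)$ has at most two intervals of nonzero slope. Their lengths are at most $b(y)^3$, and they tend to zero because $\varphi(y,\cdot)$ vanishes at infinity. By dominated convergence, $\limsup\calB(\varphi^Z)\le\calB(\varphi)$. We may thus assume that $\varphi=0$ for $|z|\ge Z$.

\medskip\noindent{\bf Step 2. Discretization in $z$.}
Let $z_j:=(j+\tau)\rho$ with $\rho>0$ and $\tau\in(0,1)$. For functions $u_j(y)$ whose increments $d_j:=u_{j+1}-u_j$ satisfy $|d_j|\le\rho$ we define
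\[
\Pi(u)(y,z):=u_j(y)+[d_j(y)]_{z-z_j}\qquad\text{for }z_j\le z\le z_{j+1}.
\]
Its slopes in $z$ lie in $\{-1,0,1\}$. Moreover, $\nabla_y\Pi(u)$ equals $\nabla u_j$ where $z-z_j<|d_j|$ and $\nabla u_{j+1}$ where $z-z_j>|d_j|$. In particular, if only finitely many $u_j$ are nonzero, then $\Pi$ is continuous with respect to $H^1$ convergence.

We choose $u_j:=\varphi(\cdot,z_j)$. The average over $\tau$ of $\|\nabla_y\Pi(u)-\nabla_y\varphi\|_{L^2}^2$ is at most $2\sup_{|h|\le\rho}\|\nabla_y\varphi(\cdot,\cdot+h)-\nabla_y\varphi\|^2_{L^2}$. For suitable $\tau=\tau(\rho)$ we therefore have $u_j\in H^1(\R^2)$, and $\nabla_y\Pi(u)\to\nabla_y\varphi$ in $L^2$ as $\rho\to0$.

On a cell $(z_j,z_{j+1})$ that is contained in a layer, or meets no layer, we have $\Pi(u)=\varphi$. On any other cell, $\Pi(u)$ has one interval of nonzero slope, of length $|d_j|\le\sum_I|I\cap(z_j,z_{j+1})|$. Each layer meets at most two cells that it does not contain. Hence
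\[
\|\partial_z\Pi(u)-\partial_z\varphi\|_{L^1}\le4\int\sum_I\min\{|I|,\rho\}\dd y,\qquad\calB(\Pi(u))\le\calB(\varphi)+2\int\sum_I\min\{|I|,\rho\}^{1/3}\dd y,
\]
and both integrals tend to zero. After relabeling we may assume that $\varphi=\Pi(u)$, with $u_j\in H^1(\R^2)$ and $u_j=0$ unless $0<j<j_0$.

\medskip\noindent{\bf Step 3. Approximation in $y$.}
We multiply all $u_j$ by a cutoff which equals $1$ on a large disk. Outside the disk the new $b$ is bounded by the integrable function $\sum_j|d_j|^{1/3}$. We may thus assume that the $u_j$ have compact support.

Let $v_j^k\to d_j$ in $H^1$ be piecewise affine and supported in a fixed disk. Choose $\eps_k\to0$ so slowly that $|\{|v^k_j-d_j|>\eps_k\rho/2\}|\to0$, and set $d^k_j:=[(1+\eps_k)v^k_j]_\rho$. Then $d_j^k\to d_j$ in $H^1$. Along a subsequence, for almost every $y$, we have $d^k_j(y)\to d_j(y)$, with equality for large $k$ whenever $|d_j(y)|=\rho$. We define
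\[
u^k_j:=\sum_{0\le i<j}d^k_i\quad\text{for }0\le j\le j_0,\qquad u^k_{j_0+j}:=\Big(1-\frac j{j_0}\Big)u^k_{j_0}\quad\text{for }0\le j\le j_0,
\]
and $u_j^k:=0$ otherwise. The increments are bounded by $\rho$ and $u^k_j\to u_j$ in $H^1$. Hence $\varphi_k:=\Pi(u^k)$ is piecewise affine, has compact support, and converges to $\varphi$ in $H^1$.

A layer of $\varphi$ consists of consecutive cells with $|d_j|=\rho$ and of an initial part of the next cell. For large $k$, the corresponding pieces of $\varphi_k$ again form one interval of constant slope, and its length converges. The finitely many other intervals of nonzero slope have vanishing length. Dominated convergence gives $\limsup\calB(\varphi_k)\le\calB(\varphi)$.
\end{proof}

\begin{thrm}[Upper bound]\label{th:upper}
Let $\varphi\in\calA$ with $\calV(\varphi)=1$ and $\calB(\varphi)<\infty$, and fix a frame. There are configurations $\chi^\delta$ with $\delta^2\int\chi^\delta_M=1$ which converge to $\varphi$ and satisfy $\limsup_{\delta\to0}I_\delta(\chi^\delta)\le\calE_+(\varphi)$.
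\end{thrm}
\begin{proof}
We take $n\in N_1$ and centers at the origin. By Lemma \ref{lem:density}, a dilation in $y$ that restores $\calV=1$, and a diagonal argument, it suffices to treat piecewise affine $\varphi$ with compact support, and to allow an arbitrarily small error in the energy. Fix $\eps>0$, and let $\Phi$ and $X$ be as in Lemma \ref{lem:KM}.

\medskip\noindent{\bf Step 1. Construction.}
Up to a null set, $\{\partial_z\varphi\ne0\}$ is a finite disjoint union of prisms
\[
P=\{(y,z):y\in T,\ z_-(y)<z<z_+(y)\},
\]
where $T$ is an open triangle, $z_\pm$ are affine, and $(z_-(y),z_+(y))$ is a layer. Let $l:=\frac12\sup_T(z_+-z_-)$. Subdividing the triangles we achieve $\sum_P|T|(2l)^{1/3}\le\calB(\varphi)+\eps$.

In what follows the sign $\pm$ is that of $\partial_z\varphi$ on $P$. We choose $m\in N_2$ for the upper sign and $m\in N_3$ for the lower one, and set $\lambda:=(2l^2/q_+)^{1/3}$. On $P_\delta:=\{x:(\delta x',z)\in P\}$ we define
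\[
s_0:=\frac{\min\{z-z_-(\delta x'),\,z_+(\delta x')-z\}}l,\qquad s:=\min\Big\{s_0,\frac{\dist(x',\partial T/\delta)}l\Big\},\qquad t:=\frac{x\cdot m}{\lambda\delta}+\tau .
\]
Then $s\in[0,1]$, $|\nabla s|\le C$, and $s=0$ on $\partial P_\delta$. The shifts $\tau=\tau_P\in\T$ and a threshold $\vartheta\in(0,1)$ are independent, uniformly distributed random variables, and $\E$ denotes the expectation. With $\sigma:=\delta^3$ we set
\[
\chi_1:=\one_{\{X_\sigma(s,t)>\vartheta\}}\qquad\text{in }P_\delta .
\]
We fill the rest of $P_\delta$ with variant $3$ for the upper sign and with variant $2$ for the lower one. Outside the prisms $\chi:=0$. Thus $\chi_M=|\partial_z\varphi|$ in plate coordinates, and by \eqref{eq:wells}
\[
A_\chi=\pm\big(D_1+(3\chi_1-1)D_m\big)\qquad\text{in }P_\delta .
\]
For every $G\ge0$ on $(0,1)\times\T$ we have
\begin{equation}\label{eq:average}
\E\,\delta^2\int_{P_\delta}G(s,t)\dd x\le(2l|T|+C\delta)\int_0^1\!\fint_\T G .
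\end{equation}
Indeed, the expectation replaces $G$ by its average in $t$. On the set $\{s=s_0\}$ we then integrate in $z$. On the set $\{s<s_0\}$ we integrate in $x'$, using that $\partial T/\delta$ has length $C/\delta$. This second set contributes only to the term $C\delta$.

\medskip\noindent{\bf Step 2. Interfacial energy.}
The boundaries $\partial P_\delta$ have area at most $C\delta^{-2}$. Inside $P_\delta$ each interface is counted twice. The coarea formula, \eqref{eq:average} and Lemma \ref{lem:KM}(iii) give
\begin{align}
\E\,\delta^3J^s(\chi)&\le C\delta+\sum_P2\,\E\,\delta^2\int_{P_\delta}\Big(\frac1\lambda|\partial_tX_\sigma|+C\delta|\partial_sX_\sigma|\Big)(s,t)\dd x\nonumber\\
&\le\sum_P2|T|\,\frac{2l}\lambda\,k_2+o(1),\label{eq:ubsurf}
\end{align}
since $\delta\|\partial_sX_\sigma\|_{L^1}=o(\delta\sigma^{-1/3})=o(1)$.

\medskip\noindent{\bf Step 3. Elastic energy.}
Let $w_P:=\lambda\delta\,\Phi(s,t)$ in $P_\delta$ and $w_P:=0$ elsewhere. Approximating $\Phi$ by smooth functions that vanish at $s=0$ and using \eqref{eq:average}, we see that almost surely $w_P\in H^1(\R^3)$ and the chain rule holds. For $u:=2\varphi(\delta x',z)\,n^*+\sum_P\pm2w_P\,m^*$ we find
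\[
e(u)-A_\chi=2\delta\,n^*\odot\nabla_y\varphi+\sum_P\pm\one_{P_\delta}\Big(2\lambda\delta\,\partial_s\Phi(s,t)\,m^*\odot\nabla s+3(X(s,t)-\chi_1)D_m\Big).
\]
The average of $|X-\chi_1|^2$ over $\vartheta$ equals $|X-X_\sigma|$. By \eqref{eq:average}, the expected squared $L^2(\R^3)$ norm of the last term is at most $C\delta^{-2}o(\sigma^{2/3})=o(1)$. With an error of the same type we may replace $s$ by $s_0$ and $\nabla s$ by $(\partial_zs_0)n$ in the middle term. Indeed, $\nabla s_0=(\partial_zs_0)n+O(\delta)$, and the set $\{s<s_0\}$ lies within distance $l$ of the lateral boundary and contributes $O(\delta)$. Up to this error,
\[
e(u)-A_\chi=F_0+\sum_PF_P,\qquad F_0:=\delta\,G_0(\delta x',z),\qquad F_P:=\delta\,G_P(\delta x',z,t(x)),
\]
with the following square integrable functions, which do not depend on $\delta$:
\[
G_0:=2n^*\odot\nabla_y\varphi,\qquad G_P(y,z,t):=\pm2\lambda\one_P\,\partial_s\Phi(s_0,t)\,\partial_zs_0\ m^*\odot n .
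\]
Since $\Phi$ is odd, $\E F_P=0$. By independence, $\E\calM(F_0+\sum_PF_P)=\calM(F_0)+\sum_P\E\calM(F_P)$. A change of variables and dominated convergence yield
\[
\calM(F_0)=\int M(\delta\zeta'+\zeta_3n,\hat G_0(\zeta))\dd\zeta\longrightarrow\int M(n,G_0)=\int Q_n^+(\nabla_y\varphi).
\]
We expand $G_P=\sum_{j\ne0}G_{P,j}(y,z)e^{2\pi ijt/L}$. The average over $\tau$ removes the mixed terms, and therefore
\begin{align*}
\E\calM(F_P)&=\sum_{j\ne0}\int M\Big(\frac{2\pi j}{L\lambda\delta}m+\delta\zeta'+\zeta_3n,\ \hat G_{P,j}(\zeta)\Big)\dd\zeta\\
&\longrightarrow\int_P\fint_\T M(m,G_P)\le2|T|\,\frac{q_+\lambda^2}l\,k_1 .
\end{align*}
In the last step we used $M(m,2m^*\odot n)=q_+$ and $|\partial_zs_0|=1/l$.

\medskip\noindent{\bf Step 4. Conclusion of the proof.}
The choice of $\lambda$ gives $q_+\lambda^2/l=2l/\lambda=(4q_+l)^{1/3}$. By \eqref{eq:fourier}, \eqref{eq:ubsurf} and Step 3,
\[
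\limsup_{\delta\to0}\E I_\delta(\chi)\le\int Q^+_n(\nabla_y\varphi)+(16q_+)^{1/3}(\kappa+\eps)(\calB(\varphi)+\eps).
\]
We choose a realization with $I_\delta(\chi)\le\E I_\delta(\chi)$. As the energy is bounded, Proposition \ref{prop:structure} below, whose proof does not use this section, shows that $\chi_1\weakto\frac13|\partial_z\varphi|$. The other two limits in \eqref{eq:conv} then follow from the construction.
\end{proof}

\subsection{Comments on the limit problem}\label{sec:comments}
We first remove the material parameters. An area-preserving dilation of the two $y$ axes turns $\calE_\pm$ into $a_\pm\calD+b_\pm\calB$, with $a_\pm:=(2\gamma p_\pm)^{1/2}$. Replacing $\varphi$ by $\lambda\varphi(y/\mu,z/\lambda)$ multiplies $\calD$, $\calB$ and $\calV$ by $\lambda^3$, $\mu^2\lambda^{1/3}$ and $\mu^2\lambda$, respectively. The choice $\mu^2\lambda=v$, $\lambda^{11/3}=vb_\pm/a_\pm$ shows that
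\begin{equation}\label{eq:scaling}
\inf_{\calV=v}\calE_\pm=c_\pm v^{9/11}\qquad\text{and, in the same way,}\qquad\inf_{\calV=v}(\calD+\calB)=c_*v^{9/11}.
\end{equation}
The minimizers of these problems are related by dilations of the axes. The profile $(1-|y|-|z|)_+$ shows that $c_*<\infty$.

The natural candidate for a minimizer is a lens made of two layers, $\varphi=(h(y)-|z|)_+$. The next proposition excludes this and every other solid shape. The reason is that thin layers are expensive per unit volume. Where two of them touch, one can replace a little martensite by austenite without increasing $\calD$ to first order.

\begin{prpstn}[Minimizers enclose austenite]\label{prop:gaps}
Let $\varphi$ minimize $\calD+\calB$ in $\calA$ under the constraint $\calV=1$. Then, for all $y$ in a set of positive measure, the set $\{z:\partial_z\varphi(y,z)\ne0\}$ does not agree with an interval up to a null set.
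\end{prpstn}
\begin{proof}
Assume that for almost every $y$ this set is an interval, of length $h(y)\ge0$. Then $\varphi(y,\cdot)$ vanishes outside the interval, and $\nu(y):=\|\varphi(y,\cdot)\|_{L^2(\R)}\le h(y)^{3/2}$. Difference quotients show that $\nabla\nu\in L^2$. Fix $\nu_0>0$ and set $\zeta:=(\nu_0-\nu)_+$. The Sobolev function $\zeta$ is not constant, because $\varphi\ne0$ and $h\in L^1$. Hence it does not take only the values $0$ and $\nu_0$, and $\{0<\nu<\nu_0\}$ has positive measure.

For $v\in L^2(\R)$ and $c\ge0$ let $P_cv:=[v]_t$, where $t$ is the least level in $[0,\infty]$ with $\int(|v|-t)_+\le c$. Then $P_c$ is the proximal map of the convex function $c\|\cdot\|_{L^\infty}$, and hence it is $1$-Lipschitz on $L^2(\R)$. Let $U:=\{|v|>t\}$. If $v$ is $1$-Lipschitz and $c,t>0$, then $c\le|U|^2/4$. For almost every such $c$ we have $\mathrm dt/\mathrm dc=-1/|U|$, and so $\|\partial_cP_cv\|_{L^2}=|U|^{-1/2}\le c^{-1/4}$. It follows that
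\[
\|P_cv-P_{c'}v\|_{L^2}\le\tfrac43|c^{3/4}-c'^{3/4}|.
\]
We define $\varphi_\eps(y,\cdot):=P_{c(y)}\varphi(y,\cdot)$ with $c(y):=\eps^2\zeta(y)^{4/3}$. The two Lipschitz estimates, applied to difference quotients, show that $\varphi_\eps\in\calA$ and
\[
\calD(\varphi_\eps)^{1/2}\le\calD(\varphi)^{1/2}+\tfrac43\eps^{3/2}\|\nabla\zeta\|_{L^2}.
\]
By assumption $|\partial_z\varphi|=1$ almost everywhere on $U=U(y)$, so that $\calV(\varphi_\eps)=1-v_\eps$ with $v_\eps:=\int|U(y)|\dd y$. If $0<\nu(y)<\nu_0$, then $|U(y)|\ge2\eps\zeta(y)^{2/3}$ for small $\eps$. By Fatou's lemma, $\liminf_{\eps\to0}v_\eps/\eps>0$.

Only columns with $\nu<\nu_0$ are modified. In these, every layer $I$ satisfies $|I|^3/12\le\nu_0^2$. It is replaced by the interval $I\setminus U$, and $|I|^{1/3}-|I\setminus U|^{1/3}\ge\frac13|I|^{-2/3}|I\cap U|$. With \eqref{eq:scaling} we obtain
\[
c_*(1-v_\eps)\le c_*(1-v_\eps)^{9/11}\le\calD(\varphi_\eps)+\calB(\varphi_\eps)\le c_*+C\eps^{3/2}-\tfrac13(12\nu_0^2)^{-2/9}v_\eps .
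\]
This is a contradiction if first $\nu_0$ and then $\eps$ are chosen small.
\end{proof}

\section{Lower bound}\label{sec:lower}
The proof has four parts. In Section \ref{sec:waves} we split the strain into six waves and bound the energy from below by a local functional of them. In Section \ref{sec:concentration} we show that the volume concentrates in plates. In Section \ref{sec:structure} we identify the structure inside a plate, and in Section \ref{sec:plate} we estimate its energy. The results are combined in Section \ref{sec:conclusion}.

Throughout, $\chi=\chi^\delta$ is a sequence with $\delta\to0$, $\delta^2\int\chi_M=1$ and $I_\delta(\chi)\le C$. We mostly omit the index $\delta$.

\subsection{Decomposition into six waves}\label{sec:waves}
Fix a small $\omega>0$. For $m\in N$ let $\rho_m:\R^3\setminus\{0\}\to[0,1]$ be smooth, even and $0$-homogeneous. We require that it is supported in the cone $\{|\xi_m^\perp|\le\omega|\xi\cdot m|\}$ and equals $1$ on the cone with $\omega/2$ in place of $\omega$. The six cones are disjoint. We define
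\[
\hat g_m:=\tfrac12\rho_m\,D_m:\hat A_\chi,\qquad\hat\phi_m:=\frac{\hat g_m}{i\delta\,\xi\cdot m},\qquad r:=A_\chi-\sum_{m\in N}g_mD_m .
\]
Then $\phi_m\in L^6$, $\nabla\phi_m\in L^2$ and $g_m=\delta\,m\cdot\nabla\phi_m$. We shall also use the averages
\[
g_m^L(x):=\fint_0^Lg_m(x+\delta tm)\dd t=\frac{\phi_m(x+\delta Lm)-\phi_m(x)}L
\]
and the measure
\[
\mu_\delta:=\delta^2\sum_{m\in N}Q^-_m(\nabla\phi_m)\dd x+\delta^3\sum_{i=1}^3|D\chi_i| .
\]

\begin{lmm}\label{lem:waves}
The following holds, where $C_1$ depends only on $W$, while $C$ may depend on $\omega$.
\begin{itemize}
\item[(i)] $(1-C_1\omega)\,\mu_\delta(\R^3)\le I_\delta(\chi)$.
\item[(ii)] $\|r\|_2\le C\delta$ and $\|\nabla_m^\perp\phi_m\|_2+\|g_m\|_2+\|g_m\|_4+\|r\|_4\le C$.
\item[(iii)] $\|g_m(\cdot+h)-g_m\|_2^2\le C|h|/\delta$ for all $h$, and $\|g_m(\cdot+h)-g_m\|_2\le C|h|^{1/3}$ if $h\perp m$.
\item[(iv)] If $m\ne n$, then $\delta^2\int_{\{|x\cdot n|<Z\}}|g_m^L|^2\dd x\le CZ/L$ for all $Z,L>0$.
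\end{itemize}
\end{lmm}
\begin{proof}
(i), (ii): Let $m\in N_i$ and $\xi=m+\eta$, with $\eta\perp m$ and $|\eta|\le\omega$. A trace-free diagonal matrix can be written as $a=gD_i+hA_i$, where $g=\frac12D_i:a$. Since $D_i=2m^*\odot\xi-2m^*\odot\eta$, we have $M(\xi,a)=M(\xi,a')$ with $a':=hA_i-2g\,m^*\odot\eta$.

The matrix $a'$ lies in the span of $A_i$, $m^*\otimes m^*$ and $m^*\odot e_i$. On this space $M(m,\cdot)$ is positive definite, because the restrictions of the three matrices to $m^\perp$ are linearly independent. Smoothness of $M$ gives $M(\xi,a')\ge(1-C_1\omega)M(m,a')$. Therefore
\[
M(\xi,a)\ge(1-C_1\omega)\,g^2Q_m^-(\eta)\qquad\text{and}\qquad h^2\le CM(\xi,a).
\]
Next, suppose that $a\ne0$ and $M(\xi,a)=0$ for some $\xi\neq0$. Then $a=b\odot\xi$ is singular, hence a multiple of some $D_i$, and $\xi$ is parallel to an element of $N_i$. By compactness, $|a|^2\le CM(\xi,a)$ outside the six smaller cones.

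We apply these estimates to the real and the imaginary part of $\hat A_\chi(\xi)$ and integrate. This proves (i) and the bounds on $\|r\|_2$ and $\|\nabla^\perp_m\phi_m\|_2$. The other bounds follow from $\|A_\chi\|_p\le C$ and Mikhlin's multiplier theorem.

(iii): We have $\|A_\chi(\cdot+h)-A_\chi\|_2^2\le C\delta^2|h|J^s(\chi)\le C|h|/\delta$, and the same follows for $g_m$. In particular $\|g_m-g_m^L\|_2\le CL^{1/2}$. By (ii), $\|\nabla_m^\perp g_m^L\|_2\le C/L$. For $h\perp m$ we obtain $\|g_m(\cdot+h)-g_m\|_2\le CL^{1/2}+C|h|/L$, and we choose $L=|h|^{2/3}$.

(iv): Choose $v\perp m$ with $v\cdot n=1$. Integration along $v$ shows that for every $z$
\[
\delta^2\int_{\{x\cdot n=z\}}|g_m^L|^2\le2\|g^L_m\|_2\|v\cdot\nabla g_m^L\|_2\le C/L.\qedhere
\]
\end{proof}

We set $G_i:=\sum_{m\in N_i}g_m$, so that
\begin{equation}\label{eq:diag}
A_\chi-r=\operatorname{diag}(G_3-G_2,\ G_1-G_3,\ G_2-G_1).
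\end{equation}

\subsection{Concentration of the volume in plates}\label{sec:concentration}
\begin{prpstn}\label{prop:vanishing}
For small $\eta>0$ let $E_\eta$ be the set of all $x$ such that $\delta^2\int_{x+K^m_\delta(2)}\chi_M\le\eta$ for every $m\in N$. Then
\[
\limsup_{\delta\to0}\ \delta^2\int_{E_\eta}\chi_M\dd x\le C\eta^{1/13}.
\]
\end{prpstn}
\begin{proof}
Let $\psi:=(1-\dist(\cdot,E_\eta))_+$. We have $\det A_\chi=-2\chi_M$. The determinant of the right-hand side of \eqref{eq:diag} is a sum of terms $\pm G_i^2G_j$ with $i\ne j$, since the two terms $G_1G_2G_3$ cancel. In view of Lemma \ref{lem:waves}(ii), it suffices to estimate
\[
\delta^2\int\psi\,G_i^2\,g_m\dd x\qquad\text{for }m\in N\setminus N_i .
\]
We use two parameters $\rho,\sigma\in(0,\frac12)$.

\medskip\noindent{\bf Step 1. Averaging along $e_i$.}
Both normals in $N_i$ are orthogonal to $e_i$. By Lemma \ref{lem:waves}(ii),(iii) and H\"older's inequality, a translation by $he_i$ with $|h|\le\rho$ changes $\psi G_i^2$ by at most $C\rho^{1/3}$ in the norm $\|\cdot\|_{4/3}$. With an error $C\rho^{1/3}$ we may therefore replace $g_m$ by $\bar g_m:=\fint_0^\rho g_m(\cdot+he_i)\dd h$.

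\medskip\noindent{\bf Step 2. Averaging over a plate.}
Let $H$ be the normalized characteristic function of $K^m_\delta(\sigma)$, and let $\tilde H$ be the multiplier of the convolution with $H$. Then
\[
|1-\tilde H(\xi)|\le C\sigma\big(|\xi|+|\xi_m^\perp|/\delta\big),\qquad|\tilde H(\xi)|\le\min\Big\{1,\frac{C\delta}{\sigma|\xi_m^\perp|}\Big\}.
\]
On the support of $\hat g_m$ we have $|\xi\cdot e_i|\ge|\xi|/2$. The averaging in Step 1 thus multiplies $\hat g_m$ by a factor of modulus at most $C/(\rho|\xi|)$, and
\[
\|\bar g_m-H*\bar g_m\|_2\le\frac{C\sigma}\rho\big(\|g_m\|_2+\|\nabla_m^\perp\phi_m\|_2\big)\le\frac{C\sigma}\rho .
\]

\medskip\noindent{\bf Step 3. Comparison with the local volume.}
On the support of $1-\rho_m$ we have $|\xi|\le C|\xi^\perp_m|$. We use $|\hat A_\chi|\le C\delta^{-2}$ for $|\xi|\le\delta^{3/4}$ and the decay of $\tilde H$ for $|\xi|>\delta^{3/4}$, and obtain
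\[
\big\|H*\big(g_m-\tfrac12D_m:A_\chi\big)\big\|_2^2\le C\delta^{1/4}+C\sigma^{-2}\delta^{1/2}\longrightarrow0 .
\]
If $\psi(x)>0$ and $0\le h\le\rho$, then $x+he_i+K^m_\delta(\sigma)\subset x_0+K^m_\delta(2)$ for some $x_0\in E_\eta$. Hence $|H*A_\chi|(x+he_i)\le C\sigma^{-3}\eta$. Altogether,
\[
\limsup_{\delta\to0}\delta^2\int\psi\chi_M\dd x\le C\big(\rho^{1/3}+\sigma/\rho+\sigma^{-3}\eta\big),
\]
and we choose $\rho=\eta^{3/13}$ and $\sigma=\eta^{4/13}$.
\end{proof}

\subsection{The structure inside a plate}\label{sec:structure}
We need the rigidity of stress-free states \cite{DM,CO12} in the presence of austenite. For completeness we include a short proof.

\begin{lmm}[Stress-free states]\label{lem:rigid}
For $m\in N$ let $g_m\in L^2_\loc(\R^3)$ depend only on $x\cdot m$. If $\sum_mg_mD_m\in\{0,A_1,A_2,A_3\}$ almost everywhere, then at most one $g_m$ is not constant.
\end{lmm}
\begin{proof}
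The function $G_i=\sum_{m\in N_i}g_m$ does not depend on $x_i$, and by \eqref{eq:diag} we have $G_3(x_1,x_2)-G_2(x_1,x_3)\in\{0,1,-2\}$. In this set the sum of two elements determines the pair. Hence it cannot contain all of $a-b$, $a'-b$, $a-b'$ and $a'-b'$ with $a\ne a'$ and $b\ne b'$. For almost every $x_1$, therefore, one of $G_3(x_1,\cdot)$ and $G_2(x_1,\cdot)$ is constant.

Suppose that $G_3(x_1,\cdot)$ is constant for $x_1$ in a set $S$ of positive measure; the other case is symmetric. Write $G_3=f(x_1+x_2)+\tilde f(x_1-x_2)$. Then $\tilde f(\cdot+h)-\tilde f$ is constant for all $h\in2(S-S)$, and this set contains an interval. It follows that $\tilde f$ is affine, and then so is $f$. Since $G_3-G_2$ and $G_1-G_3$ are bounded, $G_3$ has bounded oscillation in each variable, and thus it is constant.

By symmetry, at most one $G_i$ is not constant. It takes at most two values, because no three wells lie on a line. A sum of two nonconstant functions of independent variables takes at least three values, and the assertion follows.
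\end{proof}

From now on we consider a frame with $n\in N_1$ and centers at the origin, and we write $g:=(g_m)_{m\in N}$. Let $\Sigma_0:=\{0\}\subset\R^N$. For $m\in N_2\cup N_3$ let $\Sigma_m\subset\R^N$ consist of the two vectors with
\[
g_n=\pm1,\qquad\pm g_m\in\{2,-1\},\qquad\text{all other components zero}.
\]
Here and below the upper sign refers to $m\in N_2$ and the lower one to $m\in N_3$. By \eqref{eq:wells}, these vectors represent the two variants of a twin with normal $m$.

\begin{prpstn}\label{prop:structure}
There are pairwise disjoint open sets $U_m=U^\delta_m$, $m\in\{0\}\cup N_2\cup N_3$, with the following properties. All limits refer to plate coordinates.
\begin{itemize}
\item[(i)] For all $R$ and $Z$, the set of those $x\in K_\delta^n(Z)$ for which $B_{R\delta}(x)$ is contained in no $U_m$ has vanishing measure. Moreover, $\one_{U_m}\dist(g,\Sigma_m)\to0$ in $L^2_\loc$.
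\item[(ii)] A subsequence of $\chi^\delta$ converges to some $\varphi\in\calA$. Along it, $\nabla_n^\perp\phi_n\weakto\nabla_y\varphi$ in $L^2$ and $g_n\to\partial_z\varphi$ in $L^2_\loc$.
\end{itemize}
\end{prpstn}
\begin{proof}
{\bf Step 1. Blow-up at the scale of the twins.}
We claim that for all $R$ and $Z$ the function
\[
d_R(x):=\min_m\int_{B_R}\dist^2\big(g(x+\delta w),\Sigma_m\big)\dd w
\]
tends to zero in measure on $K(Z)$. To see this, consider
\begin{align*}
F:=\ &\frac{|r|^2}{\delta^2}+\sum_{m\in N}\Big(|g_m|^2+|\nabla^\perp_m\phi_m|^2+\int_{\R^3}\frac{|g_m(\cdot+\delta h)-g_m|^2}{|h|^{7/2}}\dd h\Big)\\
&+\one_{\{|x\cdot n|<Z+1\}}\sum_{m\ne n}\sum_{k\ge1}2^{k/2}\big|g_m^{2^k}\big|^2 .
\end{align*}
By Lemma \ref{lem:waves}, $\|F\|_1\le C$. If the claim fails, then along a subsequence $\delta^2|K_\delta^n(Z)\cap\{d_R>\eps\}|\ge\eps$ for some $\eps>0$. The weak-type estimate for the Hardy--Littlewood maximal function provides points $\bar x_\delta\in K^n_\delta(Z)$ and a constant $\Lambda$ such that
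\[
d_R(\bar x_\delta)>\eps\qquad\text{and}\qquad\fint_{B_\rho(\bar x_\delta)}F\le\Lambda\quad\text{for all }\rho>0 .
\]
The functions $w\mapsto g(\bar x_\delta+\delta w)$ are then bounded in $H^{1/4}_\loc$, and a subsequence converges in $L^2_\loc$ to some $g^\infty$. This limit has three properties.

First, $\sum_mg_m^\infty D_m\in\{0,A_1,A_2,A_3\}$, by the bound on $r$. Second, $g^\infty_m$ depends only on $w\cdot m$. Indeed, the function $w\mapsto\phi_m(\bar x_\delta+\delta w)$ has derivative $g_m$ in direction $m$, and its other derivatives are $O(\delta)$ in $L^2_\loc$. Third, if $m\ne n$ and $g_m^\infty$ is constant, then $g_m^\infty=0$. Indeed, the constant equals its averages over segments of length $2^k$, so that its square is at most $\Lambda2^{-k/2}$ for every $k$.

We now apply Lemma \ref{lem:rigid}. If all $g^\infty_m$ with $m\ne n$ are constant, then $g_n^\infty D_1$ is a well, and $g^\infty=0$. Otherwise there is $m\ne n$ such that $g^\infty_m$ is not constant, $g_n^\infty$ is constant, and the other components vanish. Then $g_n^\infty D_1+g_m^\infty D_m$ takes two different values among the wells. By \eqref{eq:wells} this forces $m\in N_2\cup N_3$ and $g^\infty\in\Sigma_m$ almost everywhere. In both cases $d_R(\bar x_\delta)\to0$, a contradiction.

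\medskip\noindent{\bf Step 2. Proof of (i).}
We define
\[
U_m:=\Big\{x:\int_{B_1}\dist^2(g(x+\delta w),\Sigma_m)\dd w<1\Big\}.
\]
These sets are open. They are disjoint, because the $\Sigma_m$ have mutual distance at least $1$ and $|B_1|>4$. If $d_{R+1}(x)<1$, then $B_{R\delta}(x)\subset U_m$ for the minimizing index $m$. This proves the first assertion.

The function $f:=\min\{1,\sum_m\one_{U_m}\dist^2(g,\Sigma_m)\}$ satisfies $\int_{B_1}f(x+\delta w)\dd w\le d_2(x)$ whenever $d_2(x)<1$. By Step 1 and Fubini's theorem, $f\to0$ in $L^1_\loc$. The second assertion follows, since $g$ is bounded in $L^4$.

\medskip\noindent{\bf Step 3. Proof of (ii).}
In plate coordinates, $\varphi_\delta:=\delta\phi_n$ satisfies $\partial_z\varphi_\delta=g_n$ and $\nabla_y\varphi_\delta=\nabla_n^\perp\phi_n$. By Lemma \ref{lem:waves}(ii) and the Sobolev inequality, a subsequence converges weakly in $L^6$ to some $\varphi$, and the gradients converge weakly in $L^2$.

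We show that $g_n$ converges strongly. On the sets $\Sigma_m$ we have $(g_n)_+=\sum_{m\in N_2}\min\{|g_m|,1\}$. By (i), this identity holds for $g$ up to an error that tends to zero in $L^2_\loc$. Both normals in $N_2$ are orthogonal to $e_2$. Lemma \ref{lem:waves}(iii) therefore controls translations of the right-hand side in direction $e_2$, and translations of the left-hand side in directions orthogonal to $n$. These directions span $\R^3$. The same argument, with $N_3$ and $e_3$, applies to $(g_n)_-$. We conclude that
\[
\limsup_{\delta\to0}\|g_n(\cdot+hn)-g_n\|_{L^2(K(Z))}\le C|h|^{1/3}.
\]
For fixed $h$, the average $\fint_0^hg_n(y,z+s)\dd s=(\varphi_\delta(y,z+h)-\varphi_\delta(y,z))/h$ converges in $L^2_\loc$ by Rellich's theorem. Hence $g_n\to\partial_z\varphi$ in $L^2_\loc$.

By (i) and $\|r\|_2\to0$ we obtain $\partial_z\varphi\in\{-1,0,1\}$ and $\chi_M\to|\partial_z\varphi|$. For $m\ne n$ and fixed $L$ we have $g_m-g_m^L\weakto0$, so that Lemma \ref{lem:waves}(iv) yields $g_m\weakto0$. Thus $A_\chi\weakto\partial_z\varphi\,D_1$. Since $3\chi_i=\chi_M-(A_\chi)_{ii}$, this implies \eqref{eq:conv}.
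\end{proof}

The profile $\varphi$ is determined by \eqref{eq:conv}. In particular, it does not depend on $\omega$.

\subsection{A lower bound for one plate}\label{sec:plate}
For $\varphi\in\calA$ and $Z>1$ we define the weight $w_Z:=\min\{\ell^{-2/3},Z\}$ on the set where $\partial_z\varphi\ne0$, $|y|<Z$ and $|z|+\ell<Z$, and $w_Z:=0$ elsewhere. By monotone convergence, $\int w_Z\to\calB(\varphi)$ as $Z\to\infty$.

\begin{prpstn}\label{prop:plate}
Assume that $\chi^\delta$ converges to $\varphi$ in a frame with normal $n$. Let $O_\delta$ be obtained from the cylinder of size $Z+1$ in this frame by removing the cylinders of size $Z+1$ in finitely many frames separated from it. Then
\[
\liminf_{\delta\to0}\mu_\delta(O_\delta)\ge\int_{K(Z)}Q_n^-(\nabla_y\varphi)+b_-\int w_Z .
\]
\end{prpstn}
\begin{proof}
We use the notation of Proposition \ref{prop:structure}, and pass to a subsequence along which the lower limit is a limit.

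\medskip\noindent{\bf Step 1. Slicing.}
Fix $L>0$ and $m\in N_2\cup N_3$. We define $v_m\in\R^3$ by $v_m\cdot\eta:=Q_m^-(n,\eta)/q_-$, where $Q^-_m(\cdot,\cdot)$ is the bilinear form of $Q_m^-$. Lemma \ref{lem:Q} and the Cauchy--Schwarz inequality give
\[
v_m\cdot m=0,\qquad v_m\cdot n=1,\qquad Q_m^-(\eta)\ge q_-(v_m\cdot\eta)^2 .
\]
For $|y|<Z$ we consider the planar slice
\[
x=y/\delta+sv_m+\delta tm,\qquad(s,t)\in R:=(-Z,Z)\times(0,L).
\]
For fixed $t$, the map $(y,s)\mapsto x$ carries $\dd y\dd s$ to $\delta^2\dd x$. In plate coordinates it converges to the identity.

Let $\Phi_\delta(s,t):=\pm\phi_m(x)$, so that $\partial_t\Phi_\delta=\pm g_m$ and $\partial_s\Phi_\delta=\pm v_m\cdot\nabla\phi_m$. Let $T_\delta=T^m_\delta(y)$ be the set of those $s$ for which $x\in U_m$ for all $t\in[0,L]$. We set
\[
F^m_\delta(y):=\frac1L\int_Rq_-|\partial_s\Phi_\delta|^2+\frac1L\sum_{i=1}^3\int_{T_\delta}|\partial_t\chi_i(s,\cdot)|((0,L))\dd s .
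\]

Let $Y_\delta$ be the set of those $|y|<Z$ whose four slices lie in $O_\delta$. For small $\delta$, a removed cylinder with normal $n$ does not meet the slices. One with a different normal meets them only for $y$ in a strip of width $C\delta$. Hence $|\{|y|<Z\}\setminus Y_\delta|\to0$, and $\one_{O_\delta}\to1$ in measure on $K(Z)$. Since the sets $U_m$ are disjoint, Fubini's theorem and the slicing of $BV$ functions yield
\begin{equation}\label{eq:sliced}
\mu_\delta(O_\delta)\ge\delta^2\int_{O_\delta}Q_n^-(\nabla\phi_n)\dd x+\sum_{m\in N_2\cup N_3}\int_{Y_\delta}F_\delta^m(y)\dd y .
\end{equation}
By weak lower semicontinuity, the lower limit of the first term is at least $\int_{K(Z)}Q^-_n(\nabla_y\varphi)$.

By Proposition \ref{prop:structure}(i), $\one_{T_\delta}(s)-\one_{U_m}(x)\to0$ in measure with respect to $(y,s,t)$. Let $j=3$ if $m\in N_2$ and $j=2$ if $m\in N_3$. The same proposition, together with \eqref{eq:wells} and $\|r\|_2\to0$, then shows that
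\begin{equation}\label{eq:onslice}
\partial_t\Phi_\delta-\one_{T_\delta}(3\chi_1-1)\to0,\qquad\one_{T_\delta}(\chi_1+\chi_j-1)\to0,\qquad\one_{T_\delta}\big(\partial_z\varphi(y,s)\mp1\big)\to0
\end{equation}
in $L^2$ with respect to $(y,s,t)$. Passing to a subsequence, we may assume that \eqref{eq:onslice} holds in $L^2(R)$ for almost every $y$. Moreover, $\sum_{m\ne0}\one_{U_m}\to|\partial_z\varphi|$, and hence
\begin{equation}\label{eq:weights}
\sum_{m\in N_2\cup N_3}\int_{\{|y|<Z\}}\int_{T^m_\delta(y)}w_Z(y,s)\dd s\dd y\longrightarrow\int w_Z .
\end{equation}

\medskip\noindent{\bf Step 2. Estimate on one slice.}
Let $\lambda_Z:=(2Z^2/q_-)^{1/3}$ and $b_L:=(16q_-)^{1/3}\inf\{k(L')/L':L'\ge L/\lambda_Z\}$. We claim that for almost every $y$
\begin{equation}\label{eq:oneslice}
\liminf_{\delta\to0}\Big(F^m_\delta(y)-b_L\int_{T_\delta}w_Z(y,s)\dd s\Big)\ge0 .
\end{equation}
We may restrict to a subsequence along which $F_\delta^m(y)$ is bounded. After subtracting constants and extracting a further subsequence, $\Phi_\delta\weakto\Phi$ in $H^1(R)$.

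The functions $f_\delta:=\one_{T_\delta}(3\chi_1-1)$ are bounded and have bounded variation in $t$. They therefore differ from their averages over $(t,t+h)$ by at most $Ch$ in $L^1$. By \eqref{eq:onslice} and Rellich's theorem, these averages converge strongly to $(\Phi(s,t+h)-\Phi(s,t))/h$. Hence $f_\delta\to\partial_t\Phi$ in $L^1(R)$.

Since $f_\delta\in\{2,-1\}$ for $s\in T_\delta$ and $f_\delta=0$ otherwise, it follows that $\one_{T_\delta}\to\one_T$ in $L^1$ for some set $T$. Moreover, $\partial_t\Phi\in\{2,-1\}$ for $s\in T$, and $\partial_t\Phi=0$ for $s\notin T$. By \eqref{eq:onslice}, the functions $\one_{T_\delta}\chi_1$ and $\one_{T_\delta}\chi_j$ converge to the characteristic functions of $\{\partial_t\Phi=2\}$ and $\{\partial_t\Phi=-1\}$. Thus
\begin{equation}\label{eq:limitslice}
\liminf_{\delta\to0}F_\delta^m(y)\ge\frac1L\Big(\int_Rq_-|\partial_s\Phi|^2+\tfrac23|\partial_t^2\Phi|(R)\Big).
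\end{equation}

The map $s\mapsto\Phi(s,\cdot)\in L^2(0,L)$ is continuous. Up to a null set, $T$ is therefore the open set on which $\Phi(s,\cdot)$ is not constant. Let $I$ be one of its components. By the last limit in \eqref{eq:onslice}, $I$ is contained in a layer of $\varphi(y,\cdot)$. Hence $\ell\ge|I|$ on $I$, and $\int_Iw_Z\le|I|^{1/3}$.

If $w_Z$ does not vanish on $I$, then both endpoints of $I$ lie in $(-Z,Z)$, and $\Phi$ is constant in $t$ at each of them. Consider one half of $I$, of length $l=|I|/2$. We subtract the constant, measure $s$ from the endpoint, and write $\Phi(s,t)=\lambda\tilde\Phi(s/l,t/\lambda)$ with $\lambda:=(2l^2/q_-)^{1/3}\le\lambda_Z$. Then $\tilde\Phi$ is admissible for $k(L/\lambda)$. Since $q_-\lambda^2/l=2l/\lambda=(4q_-l)^{1/3}$, this half contributes at least
\[
(4q_-l)^{1/3}\,\frac{k(L/\lambda)}{L/\lambda}\ge\frac12b_L|I|^{1/3}
\]
to the right-hand side of \eqref{eq:limitslice}. Summing over both halves and all components proves \eqref{eq:oneslice}.

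\medskip\noindent{\bf Step 3. Conclusion of the proof.}
The expression in \eqref{eq:oneslice} is bounded from below uniformly in $y$ and $\delta$. We multiply it by $\one_{Y_\delta}$ and apply Fatou's lemma. Together with \eqref{eq:sliced} and \eqref{eq:weights}, this gives the assertion with $b_L$ in place of $b_-$. Finally, $b_L\to b_-$ as $L\to\infty$.
\end{proof}

\subsection{Conclusion of the lower bound}\label{sec:conclusion}
\begin{thrm}[Lower bound]\label{th:lower}
There are a subsequence and at most countably many pairwise separated frames, in which $\chi^\delta$ converges to profiles $\varphi_j$, such that $\sum_j\calV(\varphi_j)=1$ and $\liminf I_\delta(\chi^\delta)\ge\sum_j\calE_-(\varphi_j)$.
\end{thrm}
\begin{proof}
Let $k\in\mathbb N$ be large and $n\in N$. We choose a maximal family of disjoint translates of $K^n_\delta(2)$, on each of which $\delta^2\int\chi_M>1/k$. It has at most $k$ members. Taken over all $n$, the concentric translates of $K^n_\delta(4)$ cover the complement of the set $E_{1/k}$ from Proposition \ref{prop:vanishing}. Along a subsequence, their centers define finitely many frames.

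We treat the values of $k$ one after the other. Each time we pass to a subsequence such that $\chi^\delta$ converges in all frames found so far (Proposition \ref{prop:structure}), and such that any two frames with the same normal are either separated or at bounded distance in plate coordinates. We keep a frame only if it is separated from all those kept before. Finally we take a diagonal subsequence.

Every covering cylinder lies in a cylinder of fixed size in one of the kept frames. Proposition \ref{prop:vanishing} therefore gives $\sum_j\calV(\varphi_j)\ge1-Ck^{-1/13}$ for all $k$. Conversely, the intersection of two cylinders in separated frames has volume $o(\delta^{-2})$, so that $\sum_j\calV(\varphi_j)\le1$.

For the energy we fix finitely many of the frames and $Z>1$. From each cylinder of size $Z+1$ we remove the others, which makes them disjoint. Lemma \ref{lem:waves}(i) and Proposition \ref{prop:plate} yield
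\[
\liminf_{\delta\to0}I_\delta(\chi^\delta)\ge(1-C_1\omega)\sum_j\Big(\int_{K(Z)}Q^-_{n_j}(\nabla_y\varphi_j)+b_-\int w_Z^{j}\Big),
\]
where $n_j$ is the normal of the $j$-th frame and $w_Z^j$ is the weight associated with $\varphi_j$. We let $Z\to\infty$ and $\omega\to0$, and then let the number of frames increase.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
The upper bound by $c_+$ follows from Theorem \ref{th:upper} and \eqref{eq:scaling}. Now let $\chi^V$ be an almost minimizing sequence, and write $v_j:=\calV(\varphi_j)$ for the volumes of its profiles. Theorem \ref{th:lower} and \eqref{eq:scaling} give, along a subsequence,
\begin{equation}\label{eq:chain}
c_+\ge\liminf V^{-9/11}J(\chi^V)\ge\sum_j\calE_-(\varphi_j)\ge c_-\sum_jv_j^{9/11}\ge c_- .
\end{equation}
This proves the lower bound. Since $\calB(\varphi_j)>0$ whenever $v_j>0$, it also shows that $c_+>0$. Hence $c_*>0$ and $c_->0$. From now on let $\alpha=\infty$, so that (i) is proven.

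(ii): Equality holds throughout \eqref{eq:chain}. Therefore exactly one $v_j$ is nonzero, it equals $1$, and $\varphi_j$ is a minimizer. Since no volume is lost, the convergence of $\chi_M^V$ in $L^1_\loc$ improves to convergence in $L^1$. The converse follows from Theorem \ref{th:upper}.

Let $a$ be an accumulation point of $J^\el(\chi^V)/J(\chi^V)$. The configuration $\chi^V(\cdot/t)$ has volume $t^3V$ and energy $t^3J^\el(\chi^V)+t^2J^s(\chi^V)$. By (i), $at^3+(1-a)t^2\ge t^{27/11}$ for all $t>0$, with equality at $t=1$. Differentiating at $t=1$ gives $a=5/11$.

(iii): The first assertion is Proposition \ref{prop:gaps}. If the second one failed, there would be an almost minimizing sequence of convex nuclei. By (ii), a subsequence would converge in $L^1$ to the set $\{\partial_z\varphi\ne0\}$ of a minimizer. This set would then be convex up to a null set, in contradiction to the first assertion.

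(iv): Let $V:=(9\bar c/(11\theta))^{11/2}$, so that $\theta V=\frac9{11}\bar cV^{9/11}$. Every admissible path contains a configuration of volume $V$. Hence $\Gamma(\theta)\ge\calI(V)-\theta V=(\frac2{11}+o(1))\bar cV^{9/11}$. Conversely, let $\chi^V$ be almost minimizing. By (ii), the energy along the path $t\mapsto\chi^V(\cdot/t)$, including the driving force, is
\[
\bar cV^{9/11}\Big(\big(\tfrac6{11}+o(1)\big)t^2-\big(\tfrac4{11}+o(1)\big)t^3\Big).
\]
Its maximum is $(\frac2{11}+o(1))\bar cV^{9/11}$. Inserting the value of $V$ concludes the proof.
\end{proof}

\begin{rmrk}\label{rem:compressible}
For general moduli, \eqref{eq:chain} shows that the plates of an almost minimizing sequence satisfy
\[
\sum_jv_j^{9/11}\le\frac{c_+}{c_-}=\Big(\frac{p_+}{p_-}\Big)^{1/11}\Big(\frac{p_++4\gamma}{p_-+4\gamma}\Big)^{3/11}.
\]
For $\alpha=\beta=\gamma=1$ we have $p_+=4$ and $p_-=16/5$, and the ratio is $1.0502\ldots$ The largest volume $v$ then obeys $v^{-2/11}\le c_+/c_-$, so that $v>\frac12$. It also obeys $v^{9/11}+(1-v)^{9/11}\le c_+/c_-$, which forces $v>0.94$.

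The gap between $c_-$ and $c_+$ comes from the minimization over $r$ in the definition of $Q^-_n$. Heuristically, this relaxation can be produced by a volume fraction of order $\delta$ of secondary twins, whose cost appears to be of the same order as the gain. We do not know how much of it is realized. For $\alpha=\infty$ the optimal stresses in Lemma \ref{lem:Q} are orthogonal to all three wells, and there is nothing to gain.
\end{rmrk}

\end{document}
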